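\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\Pois}{\mathcal P\mathit{ois}^{\circlearrowright}}
\newcommand{\GC}{\mathsf{GC}_2}
\newcommand{\dGC}{\mathsf{dfcGC}_2}
\newcommand{\grt}{\mathfrak{grt}_1}
\newcommand{\Or}{\mathrm{Or}}
\newcommand{\gr}{\mathrm{gr}}

\begin{document}

\title{On universal quantizations of ordinary Poisson structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the universal Poisson cohomology of ordinary (ungraded) Poisson structures, that is, the cohomology of Kontsevich graphs modulo the Jacobi identity. It is freely generated by the cohomology of the even Kontsevich graph complex, the loop classes and the rescaling class. The main step is an acyclicity theorem for the wheeled prop of Poisson structures, which we deduce from the vanishing of the high degree cohomology of moduli spaces of curves. As a first application, every universal flow on Poisson structures comes, up to rescaling and change of coordinates, from a unique element of the Grothendieck--Teichm\"uller Lie algebra. As a second application, universal star products are classified by Drinfeld associators, both on affine spaces and on manifolds with a connection. We also show that a graph identity valid for all symplectic structures is a formal consequence of the Jacobi identity.
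\end{abstract}

\maketitle

\section{\bf Introduction}

\subsection{Deformation quantization}
Kontsevich's theorem \cite{Ko2} provides two formulas. One is a formality morphism, defined on polyvector fields of all degrees. The other is a star product, obtained by evaluating that morphism on one bivector field satisfying the Jacobi identity. Formulas of the first kind have been classified. Up to homotopy they form a torsor over the Grothendieck--Teichm\"uller group $GRT_1$, and their deformations are controlled by the graph complex $\GC$ \cite{Wi1,Do2,AM}. Khoroshkin and Merkulov \cite{KM} obtained an analogous classification for $\Z$-graded quadratic Poisson structures.

In these results a Poisson structure is a $\Z$-graded one, with components of arbitrarily high polyvector degree. The star product of an ordinary Poisson structure sees much less. It involves only graphs with two outgoing edges at each vertex, and only modulo the Jacobi identity. So the questions that motivate \cite{KM} remain to be answered for star products themselves. Can two associators give equivalent formulas? Are there formulas which come from no associator?

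Both questions concern the second universal Poisson cohomology group, about which only low order results were available. Ammar, Chloup and Gutt \cite{ACG} introduced this group and proved that universal star products are unique up to order three. Buring, Kiselev and Rutten \cite{BKR} listed the universal cocycles with at most four vertices. Kontsevich's tetrahedral cocycle \cite{Ko1} is known not to be the coboundary of a graph formula \cite{BBK}. Whether there are universal cocycles which do not come from $\GC$ is Problem~7 in Kiselev's list \cite{Ki}.

In this paper we compute the universal Poisson cohomology in all degrees and orders, and answer these questions.

\subsection{Ordinary versus $\Z$-graded Poisson structures}
A {\em Kontsevich graph} is a directed graph with legs in which every vertex has two outputs. Given a bivector field $\pi$, it defines a tensor built from the derivatives of $\pi$. A {\em Leibniz graph} is the sum of Kontsevich graphs which results when one vertex carries the Jacobiator $[\pi,\pi]$. Kontsevich graphs modulo Leibniz graphs form the wheeled prop $\Pois$ of ordinary Poisson structures. It is the degree zero cohomology of a dg free wheeled prop $\cA$, whose generators are the Taylor coefficients of polyvector fields of degree at least two (see \S 2).

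\subsubsection{\bf Theorem}\label{thmA}
{\em {\rm (i)} The projection $\cA\to\Pois$ is a quasi-isomorphism.

{\rm (ii)} If a linear combination of Kontsevich graphs vanishes on all symplectic structures in all dimensions, then it is a linear combination of Leibniz graphs.}

\smallskip

In (ii) the symplectic structures may be taken formal or, when the ground field is $\R$, smooth on $\R^N$. It follows that $\Pois$ is exactly the space of graph operations on actual Poisson structures. For example, a graph formula which is associative for symplectic structures is associative for all Poisson structures.

Part (i) is in contrast with the case of Poisson structures vanishing at the origin. There Merkulov \cite{Me1} showed that wheels create new cohomology in the minimal resolution of the prop of Lie 1-bialgebras; see also \cite{Me2}. Our proof uses the constant term of $\pi$ in an essential way. Its other input is the vanishing theorem of Chan, Galatius and Payne \cite{CGP} for marked graph complexes, which rests on Harer's bound \cite{Ha} for the cohomological dimension of mapping class groups.

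Let $\cP$ be the complex of {\em universal polyvector fields}. These are the polyvector fields given by Kontsevich graphs, with the differential $d=-[\pi,\ ]$. It is the free graded commutative algebra on its subcomplex $\cP_c$ of connected graphs. Let $\Or$ be Kontsevich's orientation morphism \cite{Ko1}, which evaluates an undirected graph on $\pi$. Let $L_k$ be the polygon with $k$ vertices.

\subsubsection{\bf Theorem}\label{thmB}
{\em The orientation morphism induces an isomorphism
$$
H^\bullet(\cP_c)\ \cong\ H^\bullet(\GC)[-2]\ \oplus\ \K\pi\ \oplus\ \bigoplus_{j\geq 0}\K\,\Or(L_{4j+1}),
$$
and $H^\bullet(\cP)$ is the free graded commutative algebra on this space. In particular $H^0(\cP)=\K$, the group $H^1(\cP)$ is spanned by the modular vector field $\Or(L_1)$, and
$$
H^2(\cP)=\K\pi\oplus\grt .
$$}

Thus every universal infinitesimal deformation of ordinary Poisson structures has the form
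$$
c\pi+\Or(\gamma)+[\pi,X],
$$
where $X$ is a universal vector field, and both $c\in\K$ and $[\gamma]\in H^0(\GC)$ are unique. This solves Kiselev's problem. It also shows that no non-zero element of $\grt$ acts by a universal change of coordinates. By the recent proof of the Deligne--Drinfeld conjecture \cite{OA,Wi2}, the Lie algebra of universal flows, modulo rescaling and changes of coordinates, is therefore free on one generator in each odd weight $\geq3$. We do not use \cite{OA,Wi2} elsewhere.

\subsection{Classification of universal star products}
A {\em universal star product} is a series
$$
f\star g=fg+\sum_{n\geq1}\hbar^nB_n(f,g),\qquad B_1(f,g)-B_1(g,f)=\{f,g\},
$$
which is associative for every Poisson structure on every affine space. Here $B_n$ is a bidifferential operator given by a fixed linear combination of Kontsevich graphs with $n$ vertices. Two such products are {\em equivalent} if they are intertwined by a series $\mathrm{id}+\sum\hbar^nT_n$ of differential operators of the same kind. {\em Covariant star products} are the analogous formulas on Poisson manifolds with a torsion-free connection \cite{ACG}; see \S\ref{sec:man}.

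\subsubsection{\bf Theorem}\label{thmC}
{\em {\rm (i)} Every universal star product is equivalent to the star product of a stable formality morphism, and this morphism is unique up to homotopy. Hence the equivalence classes of universal star products form a $GRT_1$-torsor, isomorphic to the torsor of Drinfeld associators.

{\rm (ii)} Let $\K=\R$. Restriction to the flat connection on $\R^N$ is a bijection from equivalence classes of covariant star products to equivalence classes of universal star products.}

\smallskip

So a quantization formula for ordinary Poisson structures extends, in one way up to homotopy, to all $\Z$-graded ones.

These theorems are about formulas. They do not assert that different associators give inequivalent star products for one fixed Poisson structure. Also, since we need the constant term of $\pi$, they do not classify formulas which are valid only for ordinary quadratic Poisson structures.

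\subsection{Structure of the paper}
In \S2 we define the complexes and state the results on graph cohomology that we use. Theorem~\ref{thmA} is proved in \S3, Theorem~\ref{thmB} in \S4, and Theorem~\ref{thmC} in \S5.

\subsection{Some notation}
The ground field $\K$ has characteristic zero. Differentials have degree $+1$, and $V[k]^i=V^{i+k}$. Coinvariants of finite groups are identified with invariants, and they commute with cohomology. The numbers of vertices and edges of a graph are denoted by $V$ and $E$. The number of copies of $\pi$ in an expression is called its {\em order}. In \S5 the parameter $\hbar$ only records the order, and we omit it.

\section{\bf The wheeled prop of ordinary Poisson structures and graph complexes}

\subsection{Directed graphs with legs}
A {\em graph of type $(a,b)$} is a finite directed graph with $a$ labelled out-legs and $b$ labelled in-legs. It may be disconnected, and may have tadpoles, multiple edges and directed cycles. We also allow {\em strands}, which are components without vertices joining an in-leg to an out-leg.

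For a vertex $v$, let $|v|_{out}$ be the number of its outputs and $|v|$ its valency, legs included in both. An {\em orientation} of a graph is an ordering of all outputs of all vertices, up to even permutations. Let $\cF(a,b)$ be the span of oriented graphs, with the opposite orientation giving the opposite sign. The {\em degree} and the {\em weight} of a graph are
$$
|\Gamma|=\sum_v(2-|v|_{out}),\qquad w(\Gamma)=\sum_v(|v|-2).
$$

The differential $\delta$ replaces a vertex $v$ by an edge $v'\to v''$. It sums over all $v$ and over all distributions of the half-edges at $v$ between $v'$ and $v''$. The new edge is put first in the ordering. The differential preserves the weight. Up to conventions, $\cF$ is the wheeled prop of $\Z$-graded Poisson structures of \cite{AM,KM}.

Graphs having a vertex with at most one output span a subcomplex. Let $\cA(a,b)$ be the quotient. It lies in degrees $\leq0$. Its degree zero part is spanned by the Kontsevich graphs, and the Leibniz graphs are the differentials of the graphs of degree $-1$. We set
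$$
\Pois(a,b):=H^0(\cA(a,b)).
$$
A subscript $w$ denotes the part of weight $w$.

\subsection{Evaluation of graphs}\label{sec:eval}
Polyvector fields on an $N$-dimensional space are functions of even variables $x^i$ and odd variables $\theta_i$. For even $P$ we use the Schouten bracket in the form
$$
[P,F]=\sum_i\big(\p_{\theta_i}P\,\p_{x^i}F+\p_{x^i}P\,\p_{\theta_i}F\big).
$$

A graph $\Gamma$ defines a tensor $\Phi_\Gamma(P)$ as follows. Put a copy of $P$ at each vertex. For each edge apply $\sum_i\p_{\theta_i}\otimes\p_{x^i}$ to the copies at its tail and head. For an out-leg or an in-leg with index $i$ apply $\p_{\theta_i}$ or $\p_{x^i}$ respectively. The odd operators are written in the order given by the orientation. Then multiply and set $\theta=0$. A strand gives a Kronecker symbol.

The graph $\delta\Gamma$ describes the variation of $\Phi_\Gamma(P)$ in the direction $\frac12[P,P]$. Hence elements of $\Pois$ can be evaluated on Poisson structures. The space $\cP^k$ is the part of $\Pois(k,0)$ which gives skew-symmetric tensors.

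\subsection{Reminder on graph complexes}
Let $\dGC$ be spanned by the connected non-empty graphs in $\cF(0,0)$, now placed in degree $2V-E-2$. Its differential is $\delta-Q$. Here $Q$ attaches a new univalent vertex to an old vertex in all ways, by an edge of either direction which is put first.

The complex $\GC$ is spanned by connected undirected graphs without tadpoles whose vertices are at least trivalent. An undirected graph is sent to $\dGC$ by summing over all directions of its edges. We take direct sums over the loop number until \S5, where all complexes are completed. We use two known results.

\subsubsection{\bf Theorem \cite{Wi1,DR1}}\label{thmW}
{\em The map $\GC\oplus\bigoplus_{j\geq0}\K L_{4j+1}\to\dGC$ is a quasi-isomorphism. Moreover $H^{<0}(\GC)=0$ and $H^0(\GC)\cong\grt$.}

\smallskip

Let $\mathsf G_{g,b}$ be spanned by connected undirected graphs with loop number $g$, with $b$ labelled legs and with an ordering of the edges up to sign. Tadpoles are allowed, and all vertices are at least trivalent. The degree is $2V-E$. The differential splits a vertex into two vertices which are at least trivalent.

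\subsubsection{\bf Theorem \cite[Theorem 1.6]{CGP}}\label{thmCGP}
{\em $H^j(\mathsf G_{g,b})=0$ for all $j\leq0$.}

\smallskip

Indeed, $\mathsf G_{g,b}$ is dual to the marked graph complex of \cite{CGP}, which is graded by $E-2g=2V-E-2$. For $g\geq2$ the homology of that complex vanishes in negative degrees by the cited theorem. For $g\leq1$ every graph has $2V-E=V+1-g\geq1$.

\section{\bf Cohomology of the wheeled prop $\cA$}

\subsection{An auxiliary complex}
Call a vertex {\em constant} if it has two outputs and no inputs. It stands for the value of $\pi$ at the origin.

Suppose a vertex of valency at most two is split. Then either a univalent vertex appears, or both new vertices are bivalent and the head of the new edge is not constant. Hence graphs with a non-constant vertex of valency at most two span a subcomplex of $\cF(a,b)$. Let $\cB(a,b)$ be the quotient. In $\cB$ the differential of a constant vertex is zero.

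Each $\cB(a,b)_w$ is finite-dimensional. The weight bounds the number and the valencies of the non-constant vertices, and each output of a constant vertex ends at one of these or is a leg. There is a surjection $\cB\to\cA$.

\subsubsection{\bf Lemma}\label{lemB}
{\em $H^j(\cB(a,b)_w)=0$ for $j<0$, and also for $j=0$ if $w>0$.}

\begin{proof}
The differential acts on each component separately. A component without non-constant vertices is either a strand or a constant vertex with two out-legs. These are cocycles of degree zero and weight zero. By the K\"unneth formula it suffices to show that connected graphs with a non-constant vertex have no cohomology in degrees $\leq0$.

Filter by the number of non-constant vertices. The associated graded differential $\delta_0$ splits off a constant vertex. It replaces an output of a vertex $u$, going to a target $t$, by the configuration $u\leftarrow\bullet\to t$.

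Erase the constant vertices and forget all directions. This gives a graph $G$ with legs whose vertices are at least trivalent, and $\delta_0$ does not change $G$. The summand belonging to $G$ is the space of $\mathrm{Aut}(G)$-coinvariants of a tensor product of small complexes, one for each edge and each out-leg of $G$.

An edge $uv$ contributes
$$
\K\langle u\to v,\ u\leftarrow v\rangle\longrightarrow\K\langle u\leftarrow\bullet\to v\rangle .
$$
The two generators on the left have opposite images, because the two outputs of $\bullet$ appear in opposite orders. So the cohomology is spanned by their sum. (This is the device used in \cite[Appendix K]{Wi1} to compare directed and undirected graphs.)

An out-leg is attached to its vertex either directly or through a constant vertex, and $\delta_0$ maps the first state isomorphically to the second. So there is no cohomology if out-legs are present.

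If there are no out-legs, summation over the directions of edges is a chain map from $\bigoplus_g\mathsf G_{g,b}$ to our complex. We have just seen that it is a quasi-isomorphism on associated graded complexes. It preserves degrees, since $\sum_v(2-|v|_{out})=2V-E$. Now apply Theorem~\ref{thmCGP}.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}(i)}\label{sec:A1}
We show by induction on $w$ that $\cA(a,b)_w$ has cohomology only in degree zero, for all $a$ and $b$ at once. For $w=0$ the complex itself lies in degree zero.

Let $w>0$. Call a vertex {\em low} if it has at most one output. There is an exact sequence
\begin{equation}\label{ses}
0\longrightarrow I\longrightarrow\cB(a,b)_w\longrightarrow\cA(a,b)_w\longrightarrow0,
\end{equation}
where $I$ is spanned by the graphs having a low vertex. Put
$$
\ell(\Gamma)=\sum_v\max\{0,\,2-|v|_{out}\}.
$$
Then $\ell\geq1$ on $I$, and $\ell$ is the contribution of the low vertices to the degree.

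Splitting a vertex with $m$ outputs gives vertices with $m'$ and $m''$ outputs, where $m'+m''=m+1$. If $m\leq1$, the contribution to $\ell$ grows from $2-m$ to at least $3-m$. If $m\geq2$, it grows unless $m',m''\geq2$. So $\ell$ defines a finite decreasing filtration of $I$, of Hochschild--Serre type. The graded differential leaves the low vertices alone and acts on the other vertices as the differential of $\cA$.

Cut the low vertices out of a graph, turning the half-edges that met them into legs. An edge between low vertices, or a leg at a low vertex, becomes a strand. This identifies $\gr^\ell I$ with a direct sum of complexes
$$
\big(\cA(a',b')_{w'}\otimes\chi\big)_H[-\ell].
$$
Here $H$ is the finite group permuting the low vertices and their half-edges, and $\chi$ is a sign character. Low vertices of $\cB$ are at least trivalent, so they have positive weight. Therefore $w'<w$.

By induction $\gr^\ell I$ has cohomology only in degree $\ell$. Consequently
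\begin{equation}\label{HI}
H^{\leq0}(I)=0,\qquad\text{and}\qquad H^1(I)\longrightarrow H^1(\gr^1I)\ \text{ is injective}.
\end{equation}
For $j<0$ both ends of the exact sequence
$$
H^j(\cB(a,b)_w)\longrightarrow H^j(\cA(a,b)_w)\longrightarrow H^{j+1}(I)
$$
vanish, by Lemma~\ref{lemB} and (\ref{HI}). \hfill$\square$

\subsection{Proof of Theorem \ref{thmA}(ii)}
Let $\Sigma$ be the class of formal Poisson structures $\varphi_*\pi_0$ in all even dimensions. Here $\pi_0$ is constant and non-degenerate, and $\varphi$ is a formal automorphism tangent to the identity. Over $\R$ every finite jet of $\varphi$ is the jet of a compactly supported diffeomorphism. So every finite jet of a member of $\Sigma$ is the jet of a symplectic structure on $\R^N$ which is constant outside a compact set.

We prove that $f\in\Pois(a,b)$ is zero if its value at the origin vanishes for all $\pi\in\Sigma$. A Kontsevich graph of order $n$ has weight $2n-a+b$, and $\Sigma$ is stable under rescaling. So we may assume that $f$ has a definite weight $w$, and argue by induction on $w$ for all $a,b$ at once.

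If $w=0$, the graphs are unions of strands and constant vertices. They give products of Kronecker symbols and entries of $\pi_0$. For large $N$ these are linearly independent, as one sees by giving distinct indices to the out-legs.

Let $w>0$. A graph in $\gr^1I$ has exactly one low vertex, with one output and $r\geq2$ inputs. By Lemma~\ref{lemB} and (\ref{HI}), the connecting map of (\ref{ses}) gives an injection
$$
\lambda:\ \Pois(a,b)_w\longrightarrow H^1(\gr^1I)=\bigoplus_{r\geq2}\big(\Pois(a+r,b+1)_{w-r+1}\big)_{\bS_r}.
$$
This map splits one vertex into a bivector and a vector field. Let $\xi$ be a formal vector field vanishing to second order at the origin, and insert its Taylor coefficients at the low vertex. By \S\ref{sec:eval}, $\lambda(f)$ then evaluates, up to sign, to the derivative of $f$ at $\pi$ in the direction $[\pi,\xi]$.

For $\pi\in\Sigma$ the curve $\exp(t\xi)_*\pi$ stays in $\Sigma$, so this derivative is zero. Since $\xi$ is arbitrary, every component of $\lambda(f)$ vanishes on $\Sigma$. These components have weight less than $w$, so they are zero by induction. Hence $f=0$. \hfill$\square$

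\section{\bf Cohomology of the universal Poisson complex}

\subsection{Hairy graph complex}
Theorem~\ref{thmA} allows us to replace $\cP_c$ by a complex without relations. This complex is modelled on the derivation complexes of \cite{MW,AM} and on the weighted graph complex of \cite{KM}.

A {\em hairy graph} is a pair $(\Gamma,h)$. Here $\Gamma$ is a connected non-empty oriented graph of type $(0,0)$, and $h$ assigns to each vertex a number $h(v)\geq0$ of {\em hairs}, subject to
\begin{equation}\label{adm}
|v|_{out}+h(v)\geq2 .
\end{equation}
Its degree is $2V-E$. For a fixed degree and loop number there are finitely many $\Gamma$. Let $\cK$ be spanned by hairy graphs, with infinite sums over $h$ allowed. Its differential is $D=\delta-Q$, where:
\begin{itemize}
\item $\delta$ splits a vertex $v$ as before, and sums over all decompositions $h(v)=h(v')+h(v'')$;
\item $Q$ attaches a new vertex $u$ with any number of hairs to an old vertex $v$. It does so either by an edge $u\to v$, or by an edge $v\to u$ while lowering $h(v)\geq1$ by one.
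\end{itemize}
The new edge is put first, all coefficients are $1$, and terms violating (\ref{adm}) are dropped.

To see that $D^2=0$, let $P$ be the generic polyvector field with terms of degree $\geq2$ in $\theta$. Its Taylor coefficients are free graded commutative variables, graded so that $P$ has total degree $2$, and we put $\delta P=\frac12[P,P]$. Evaluate $(\Gamma,h)$ as in \S\ref{sec:eval}, but keep at each vertex the part of degree $h(v)$ in $\theta$ instead of setting $\theta=0$. Then $D$ becomes the Chevalley--Eilenberg differential $\delta-[P,\ ]$, whose square is zero. On graphs of bounded size this evaluation is injective for large $N$, as one sees by giving distinct indices to all edges and hairs.

Evaluation on a Poisson bivector $P=\pi$ is a surjective chain map $\cK\to\cP_c$.

\subsubsection{\bf Lemma}\label{lemK}
{\em The map $\cK\to\cP_c$ is a quasi-isomorphism.}

\begin{proof}
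Fix the loop number and filter by the total number $k$ of hairs. This filtration is complete. The operator $\delta$ preserves $k$, and $Q$ raises it by (\ref{adm}). Hairs are skew-symmetrized out-legs, so the $k$-th graded piece is the connected skew-symmetric part of $\cA(k,0)[-k]$. By Theorem~\ref{thmA}(i) its cohomology is $\cP_c^k$. Hence the kernel of our map is a complete filtered complex with acyclic graded pieces, and so is acyclic.
\end{proof}

\subsection{Comparison with the directed graph complex}
The formula $F(\Gamma)=\sum_h(\Gamma,h)$ defines a chain map $F:\dGC[-2]\to\cK$. Its composition with $\cK\to\cP_c$ is the orientation morphism. There is also the rescaling cocycle
$$
r=\sum_{h\geq2}(h-1)\,(\bullet,h),
$$
which maps to $\pi$. It is closed because an edge with $h'$ hairs at its tail and $h''$ at its head has coefficient $h'+h''-1$ in both $\delta r$ and $Qr$.

Consider a graph in $\dGC$ with at least one edge. The terms of $Q$ cancel exactly those terms of $\delta$ in which a new vertex receives no old half-edge. So the differential preserves the number $s$ of univalent sources and the number $t$ of univalent sinks. Assign $(s,t)=(1,1)$ to the graph without edges. Then $\dGC$ is a direct sum of complexes indexed by $(s,t)$, and by Theorem~\ref{thmW} only the summand $(0,0)$ has cohomology. Let $\mathsf S$ be the sum of the summands with $s=0$. Its inclusion into $\dGC$ is a quasi-isomorphism.

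\subsubsection{\bf Proposition}\label{propF}
{\em The map $\mathsf S[-2]\oplus\K r\to\cK$ is a quasi-isomorphism.}

\begin{proof}
{\sf Step 1: the filtration.} A {\em pendant} is a vertex with no incoming edge, exactly one outgoing edge and exactly one hair. Deleting all pendants from a hairy graph leaves a connected non-empty graph $B$, its {\em body}. The differential does not decrease the number of vertices of the body. Filter by this number. The filtration is finite in each degree and loop number.

The graded differential $D_0$ consists of the following terms:
\begin{itemize}
\item from $\delta$: a vertex of the body loses one hair and acquires a pendant;
\item from $Q$, with an edge $u\to v$: a vertex of the body acquires a pendant;
\item from $Q$, with an edge $v\to u$: those terms in which $v$ becomes a pendant.
\end{itemize}
The last case occurs only for the graph $(\bullet,2)$. None of these terms changes the isomorphism type of the body.

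\smallskip
{\sf Step 2: the complex at one vertex.} Two pendants at the same vertex give an odd automorphism. So the summand with body $B$ is the space of $\mathrm{Aut}(B)$-coinvariants of a completed tensor product of complexes $C_v$, one for each vertex of $B$. Put $m=\max\{0,2-|v|_{out}\}$, computed in $B$. The complex $C_v$ consists of series in elements $e_h$ and $f_h$ with $h\geq m$. They stand for $v$ with $h$ hairs, without and with a pendant respectively. There are three cases.

(a) Suppose $v$ is neither isolated nor a univalent source in $B$. Then
$$
D_0\sum_{h\geq m}c_he_h=\sum_{h\geq m}(c_{h+1}-c_h)f_h .
$$
This map is surjective, and its kernel is spanned by $\sum_he_h$.

(b) Suppose $v$ is a univalent source in $B$. Then $m=1$, and $e_1$ has to be omitted because it would make $v$ a pendant. The same formula with $c_1=0$ is bijective, so $C_v$ is acyclic.

(c) Suppose $B$ has no edges. Then $m=2$, and the third kind of term gives
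$$
D_0\sum_{h\geq2}c_he_h=\sum_{h\geq2}(c_{h+1}-c_h-c_2)f_h .
$$
This map is surjective, and its kernel is spanned by $\sum_h(h-1)e_h=r$.

\smallskip
{\sf Step 3: conclusion.} Each $C_v$ is the linear dual of a complex with a countable basis, so the K\"unneth formula applies. Thus the cohomology of $D_0$ has a basis consisting of $r$ and the elements $F(B)$, where $B$ runs over the non-zero graphs in $\mathsf S$. Filter $\mathsf S[-2]\oplus\K r$ by the number of vertices. Our map is then a quasi-isomorphism of associated graded complexes, and hence a quasi-isomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
The description of $H^\bullet(\cP_c)$ follows from Lemma~\ref{lemK}, Proposition~\ref{propF} and Theorem~\ref{thmW}.

A Leibniz relation involves only one connected component, and $d$ is a derivation which preserves connectedness. So $\cP$ is the symmetric algebra of the complex $\cP_c$, and the same holds for cohomology. The class $\Or(L_{4j+1})$ has degree $4j+1$, and $H^\bullet(\GC)[-2]$ lies in degrees $\geq2$. The square of the odd class $\Or(L_1)$ is zero. This gives the statements in degrees at most two. \hfill$\square$

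\section{\bf Classification of universal star products}

\subsection{Star products as Maurer--Cartan elements}
Let $\cD$ be the Hochschild complex of polydifferential operators whose symbols are given by Kontsevich graphs. By Theorem~\ref{thmA}(ii), its part with $k$ arguments is
$$
\bigoplus_{r_1,\dots,r_k\geq0}\Pois(r_1+\dots+r_k,0)_{\bS_{r_1}\times\dots\times\bS_{r_k}} .
$$
The Hochschild differential acts only on the legs. So the Hochschild--Kostant--Rosenberg map $(\cP,0)\to\cD$ is a quasi-isomorphism in each order.

Let $\cP_+$ and $\cD_+$ be the parts of positive order, completed with respect to the order. After a degree shift they are pronilpotent dg Lie algebras, the first one with zero differential. Universal star products are the Maurer--Cartan elements of $\cD_+$ with the prescribed first term. Their equivalence is gauge equivalence.

A {\em stable formality morphism} \cite{Do2} is a formality morphism given in all dimensions by one graph formula, with the Hochschild--Kostant--Rosenberg map as its linear term. Such morphisms exist over $\mathbb Q$ \cite{Do3}. Any one of them, $U$, induces a filtered $L_\infty$ quasi-isomorphism $\cP_+\to\cD_+$. By the Goldman--Millson theorem \cite[\S4.4]{Ko2}, \cite{DR2}, it gives a bijection between equivalence classes of universal star products and the set
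$$
\mathcal M=\big\{\Pi=\pi+\Pi_2+\Pi_3+\dots\in\cP_+^2\ :\ [\Pi,\Pi]=0\big\}\big/\exp(\cP_+^1).
$$

A degree zero cocycle $\gamma$ of the completed complex $\GC$ acts on polyvector fields as an $L_\infty$ derivation given by graphs, and coboundaries act trivially up to homotopy \cite{Ko1,Wi1}. So $GRT_1=\exp H^0(\GC)$ acts on $\mathcal M$. If the lowest term $\gamma_n$ of $\gamma$ has $n$ vertices then, with the usual normalization,
\begin{equation}\label{flow}
\exp(\gamma)(\Pi)=\Pi+\Or(\gamma_n)+(\text{terms of order}>n).
\end{equation}

\subsubsection{\bf Proposition}\label{propM}
{\em The action of $GRT_1$ on $\mathcal M$ is free and transitive.}

\begin{proof}
Let $\Pi$ represent a point of $\mathcal M$. Suppose that $\Pi$ and $T\,g(\pi)$ agree in orders below $n\geq2$, where $T$ is a gauge transformation and $g$ is the exponential of a graph cocycle. Let $\beta$ be their difference in order $n$. The Maurer--Cartan equations in order $n+1$ give $[\pi,\beta]=0$. By Theorem~\ref{thmB},
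$$
\beta=\Or(\gamma)+[X,\pi],
$$
where $\gamma$ is a cocycle with $n$ vertices and $X$ has order $n-1$. Replace $g$ by $\exp(\gamma)g$ and $T$ by $\exp(X)T$. By (\ref{flow}) the agreement now extends to order $n$. The process converges, so the action is transitive.

It remains to show that the stabilizer of $[\pi]$ is trivial. Suppose $\exp(\gamma)(\pi)=\exp(X)\pi$ with $[\gamma]\neq0$. We may assume that the lowest term $\gamma_n$ is not exact. Let $X_j$ be the lowest term of $X$. If $j<n-1$, then $[X_j,\pi]=0$. In that case $\exp(-X_j)$ fixes $\pi$, and replacing $\exp(X)$ by $\exp(X)\exp(-X_j)$ raises $j$. So we may assume $j\geq n-1$. Then $\Or(\gamma_n)=[X_{n-1},\pi]$, which contradicts Theorem~\ref{thmB}.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}(i)}
By Dolgushev's theorem \cite{Do2} and Theorem~\ref{thmW}, the map $g\mapsto U\circ g$ is a bijection from $GRT_1$ to the set of homotopy classes of stable formality morphisms. Homotopies are given by graphs, so homotopic morphisms have equivalent star products. The star product of $U\circ g$ is $U(g(\pi))$. By Proposition~\ref{propM}, these products represent every equivalence class exactly once.

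Finally, homotopy classes of stable formality morphisms and Drinfeld associators are isomorphic $GRT_1$-torsors; see \cite{Do2,RW}. \hfill$\square$

\subsection{Star products on manifolds}\label{sec:man}
From now on $\K=\R$. Consider Poisson manifolds with a torsion-free connection $\nabla$ of curvature $R$. A tensor is {\em covariant} if it is obtained by a fixed formula, contracting indices of $\pi$, $R$ and their covariant derivatives. A polydifferential operator is covariant if its coefficients with respect to symmetrized covariant derivatives are covariant tensors. Covariant star products and their equivalences are defined as in \S1.3, using such operators. This is the setting of \cite{ACG}, except that we also allow contractions within a single tensor.

Let $\cP_\nabla$ be the complex of covariant polyvector fields.

\subsubsection{\bf Proposition}\label{propN}
{\em Restriction to the flat connection gives an injection $H^2(\cP_\nabla)\to H^2(\cP)$.}

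\begin{proof}
{\sf Step 1: auxiliary fields.} Let $\cP[t_1,\dots,t_p]$ be the complex of polyvector fields given by graphs which, besides $\pi$, depend linearly on $p$ further fields. The differential is still $-[\pi,\ ]$. Each $t_i$ is one of four types:
\begin{itemize}
\item[$C$:] an arbitrary field $C^k_{ij}$, symmetric in $i,j$;
\item[$\rho$:] such a field, entering only through $\rho^k_{lij}=\p_lC^k_{ij}-\p_iC^k_{lj}$ and its derivatives;
\item[$\xi$:] an arbitrary vector field;
\item[$\alpha$:] an affine vector field.
\end{itemize}
By Theorem~\ref{thmA}(ii), such an expression is the same as an element of $\Pois$ contracted with the jets of these fields. Substitute $C^k_{ij}=\p_i\p_j\xi^k$, and then restrict $\xi$ to be affine. This gives a sequence of complexes
\begin{equation}\label{four}
0\to\cP[\rho,\dots]\to\cP[C,\dots]\to\cP[\xi,\dots]\to\cP[\alpha,\dots]\to0 .
\end{equation}
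It is exact because the symmetrization $S^r\otimes S^2\to S^{r+2}$ is surjective, with kernel spanned by the derivatives of $\rho$.

\smallskip
{\sf Step 2: the middle terms of (\ref{four}) are acyclic.} Let $z$ be the vertex carrying the field of type $C$ or $\xi$. Let $r$ be the number of derivatives on it, and $k$ the polyvector degree. Filter by $r-k$. The filtration is finite in each degree and order. Up to sign, the graded differential $d_0$ applies $\theta_i\pi^{ij}\p_j$ to that field. In other words it attaches a pendant to $z$ as a derivative.

Replace $\Pois$ by its resolution $\cA$. Then $d_0$ extends to the resolution, anticommutes with $\delta$, and preserves the weight $w$ of the part built from $\cA$. On graphs $d_0$ is exact. Indeed, two such pendants give zero, so $d_0$ is a bijection from graphs with no such pendant to graphs with one.

For fixed $w$ the resolution lies in degrees from $-w$ to $0$, so both spectral sequences of this double complex converge. By Theorem~\ref{thmA}(i), $d_0$ is exact on $\cP[C,\dots]$ and on $\cP[\xi,\dots]$. Hence these complexes are acyclic.

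Applying (\ref{four}) to each of $p$ arguments in turn, we obtain
\begin{equation}\label{shift}
H^k(\cP[\rho,\dots,\rho])\cong H^{k-2p}(\cP[\alpha,\dots,\alpha]).
\end{equation}
In particular the left side vanishes for $k<2p$.

\smallskip
{\sf Step 3: $H^0(\cP[\alpha])$ is one-dimensional.} Let $f$ be a cocycle, and evaluate it on a symplectic structure on $\R^N$ which is constant outside a compact set. It is a Casimir function, so it is constant and can be computed far from the origin. There only graphs whose $\pi$-vertices are all constant contribute. All outputs of such a graph end at $\alpha$, which has at most one input. So the graph is $\mathrm{div}\,\alpha$. By the proof of Theorem~\ref{thmA}(ii), $f$ is a multiple of $\mathrm{div}\,\alpha$.

\smallskip
{\sf Step 4: the curvature filtration.} Write covariant polyvector fields in coordinates. Let $J_p\subset\cP_\nabla$ be the subcomplex of those having degree at least $p$ in the Christoffel symbols $C^k_{ij}$. The filtration is finite in each degree and order, and $J_0/J_1=\cP$.

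An infinitesimal change of coordinates $\xi$ changes $C$ by $\p\p\xi$ plus terms linear in $C$. So the lowest term of an element of $J_p$ is invariant under adding $\p\p\xi$ to $C$, and hence depends on $C$ only through $\rho$. Conversely, every such expression is the lowest term of a covariant one: replace $\p$ by $\nabla$ and $\rho$ by $R$. Thus
$$
J_p/J_{p+1}=\cP[\rho,\dots,\rho]^{\bS_p}.
$$
By (\ref{shift}) and Step 3, $\dim H^2(J_1)\leq1$.

The covariant divergence of $\pi$ satisfies $[\pi,\mathrm{div}_\nabla\pi]=\pm\pi^\sharp(\mathrm{tr}\,R)$. This is a non-zero cocycle of order two in $J_1$, already noticed in \cite{ACG}. It is not exact in $J_1$, because $J_1$ contains no vector field of order one. So it spans $H^2(J_1)$. As it is exact in $\cP_\nabla$, the map $H^2(J_1)\to H^2(\cP_\nabla)$ is zero, and the claim follows.
\end{proof}

\subsubsection{\bf Lemma}\label{lemE}
{\em Suppose two equivalent universal star products agree in orders below $n$. Then the skew-symmetric part $\beta$ of their difference in order $n$ is exact in $\cP$.}

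\begin{proof}
Applying one equivalence to both products does not change $\beta$. So by Theorem~\ref{thmC}(i) we may assume that the first one is $\star=U(\pi)$ for a stable formality morphism $U$. Write the second as $\exp(Y)\cdot\star$, and let $Y_j$ be the lowest term of $Y$.

If $j\geq n$, the difference in order $n$ is a Hochschild coboundary, and $\beta=0$. If $j<n$, then $Y_j$ is a Hochschild cocycle, that is, a vector field. The skew-symmetric part of the difference in order $j+1$ is then $\pm[\pi,Y_j]$. This proves the claim when $j+1=n$.

If $j+1<n$, then $[\pi,Y_j]=0$. Hence
$$
Z=\sum_{k\geq0}\tfrac1{k!}\,U_{k+1}(Y_j,\pi,\dots,\pi)=Y_j+\dots
$$
is a derivation of $\star$. Replace $\exp(Y)$ by $\exp(Y)\exp(-Z)$, which raises $j$, and repeat.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}(ii)}
We first prove injectivity. Let $\star$ and $\star'$ be covariant star products whose flat restrictions are equivalent, and suppose they agree in orders below $n$. Their difference in order $n$ is the sum of a covariant bivector $\beta$ with $[\pi,\beta]=0$ and the Hochschild coboundary of a covariant operator \cite[\S3]{ACG}. If $n=1$, then $\beta=0$.

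By Lemma~\ref{lemE} the flat restriction of $\beta$ is exact. By Proposition~\ref{propN}, $\beta=[\pi,X]$ for a covariant vector field $X$ of order $n-1$. With the appropriate sign, the equivalence $\exp(\pm X)$ changes nothing below order $n$ and removes $\beta$. An equivalence starting in order $n$ then removes the Hochschild coboundary. The flat restrictions remain equivalent, so we can continue with $n+1$. The composition of all these equivalences converges, and it takes $\star'$ to $\star$.

Surjectivity follows from known globalization theorems. By part (i), every class is represented by the star product of $U^K\circ\exp(\gamma)$, where $U^K$ is Kontsevich's morphism and $\gamma\in\GC$. Globalization requires a linearly equivariant morphism whose non-linear components vanish if all arguments are vector fields, or if one argument is a linear vector field. These conditions hold for $U^K$ \cite{Ko2} and for $\exp(\gamma)$ \cite{Jo}, and they are stable under composition. So the construction of \cite{Do1} applies. Its recursions involve only contractions of the curvature and of covariant derivatives, so the resulting star product is covariant \cite{ACG}. For the flat connection on $\R^N$ it returns the original formula. \hfill$\square$

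\begin{thebibliography}{ACG}

\bibitem[ACG]{ACG} M.~Ammar, V.~Chloup and S.~Gutt, {\em Universal star products}, Lett. Math. Phys. 84 (2008); arXiv:0804.1300.

\bibitem[AM]{AM} A.~Andersson and S.~Merkulov, {\em From deformation theory of wheeled props to classification of Kontsevich formality maps}, arXiv:1911.09089.

\bibitem[BBK]{BBK} A.~Bouisaghouane, R.~Buring and A.~Kiselev, {\em The Kontsevich tetrahedral flow revisited}, J. Geom. Phys. 119 (2017); arXiv:1608.01710.

\bibitem[BKR]{BKR} R.~Buring, A.~Kiselev and N.~Rutten, {\em Infinitesimal deformations of Poisson bi-vectors using the Kontsevich graph calculus}, J. Phys. Conf. Ser. 965 (2018); arXiv:1710.02405.

\bibitem[CGP]{CGP} M.~Chan, S.~Galatius and S.~Payne, {\em Topology of moduli spaces of tropical curves with marked points}, in: Facets of Algebraic Geometry, Cambridge Univ. Press, 2022; arXiv:1903.07187.

\bibitem[Do1]{Do1} V.~Dolgushev, {\em Covariant and equivariant formality theorems}, Adv. Math. 191 (2005).

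\bibitem[Do2]{Do2} V.~Dolgushev, {\em Stable formality quasi-isomorphisms for Hochschild cochains}, M\'em. Soc. Math. Fr. 168 (2021); arXiv:1109.6031.

\bibitem[Do3]{Do3} V.~Dolgushev, {\em A formality quasi-isomorphism for Hochschild cochains over rationals can be constructed recursively}, Int. Math. Res. Not. (2018).

\bibitem[DR1]{DR1} V.~Dolgushev and C.~Rogers, {\em The cohomology of the full directed graph complex}, Algebr. Represent. Theory 23 (2020); arXiv:1711.04701.

\bibitem[DR2]{DR2} V.~Dolgushev and C.~Rogers, {\em A version of the Goldman--Millson theorem for filtered $L_\infty$-algebras}, J. Algebra 430 (2015).

\bibitem[Ha]{Ha} J.~Harer, {\em The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. 84 (1986).

\bibitem[Jo]{Jo} C.~Jost, {\em Globalizing $L_\infty$-automorphisms of the Schouten algebra of polyvector fields}, Differential Geom. Appl. 31 (2013); arXiv:1201.1392.

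\bibitem[KM]{KM} A.~Khoroshkin and S.~Merkulov, {\em On deformation quantization of quadratic Poisson structures}, arXiv:2109.07793.

\bibitem[Ki]{Ki} A.~Kiselev, {\em Open problems in the Kontsevich graph construction of Poisson bracket symmetries}, arXiv:1910.05844.

\bibitem[Ko1]{Ko1} M.~Kontsevich, {\em Formality conjecture}, in: Deformation Theory and Symplectic Geometry (Ascona, 1996), Kluwer, 1997, 139--156.

\bibitem[Ko2]{Ko2} M.~Kontsevich, {\em Deformation quantization of Poisson manifolds}, Lett. Math. Phys. 66 (2003).

\bibitem[Me1]{Me1} S.~Merkulov, {\em PROP profile of deformation quantization and graph complexes with loops and wheels}, arXiv:math/0412257.

\bibitem[Me2]{Me2} S.~Merkulov, {\em Wheeled props in algebra, geometry and quantization}, arXiv:0911.3321.

\bibitem[MW]{MW} S.~Merkulov and T.~Willwacher, {\em Deformation theory of Lie bialgebra properads}, in: Geometry and Physics: A Festschrift in Honour of Nigel Hitchin, Oxford Univ. Press, 2018.

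\bibitem[OA]{OA} OpenAI, {\em The Deligne--Drinfeld conjecture}, preprint, 2026, github.com/openai/math.

\bibitem[RW]{RW} C.~Rossi and T.~Willwacher, {\em P.~Etingof's conjecture about Drinfeld associators}, arXiv:1404.2047.

\bibitem[Wi1]{Wi1} T.~Willwacher, {\em M.~Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra}, Invent. Math. 200 (2015); arXiv:1009.1654.

\bibitem[Wi2]{Wi2} T.~Willwacher, {\em The Deligne--Drinfeld conjecture after OpenAI}, arXiv:2610.15592.

\end{thebibliography}

\end{document}
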